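\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Jumps of free Fisher information]{Time reversal of free Brownian motion:\\ jumps of free Fisher information and regularity of conjugate variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq2$ we construct an $n$-tuple whose free Fisher information is discontinuous along a free Brownian motion. This answers Voiculescu's continuity problem in the negative. It also shows that Dabrowski's dissipation inequality, which was expected to be an equality, can be strict, and that the reversed process need not be a strong solution. In the positive direction, we strengthen that inequality to a resolvent bound valid at every time. In the presence of a subalgebra, we show that the conjugate variable can leave the domain of the free difference quotient at a positive time.
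\end{abstract}
\maketitle

\section*{Introduction}

The non-microstates free entropy of a self-adjoint tuple $X=(X_1,\dots,X_n)$ is defined in \cite{Vo98} by integrating the free Fisher information $\Phi(t)=\Phi^*(X_t)$ along a free Brownian motion $X_t=X+S_t$. The function $\Phi$ is non-increasing and right continuous. Voiculescu asked whether it is continuous, and the answer is known to be positive for $n=1$ (see \cite[Section 3.8]{Vo02}).

Dabrowski \cite{Dab14} studied this question by reversing time. He proved that $\overline X_s=X_{T-s}$ solves
\begin{equation}\label{eq:SDE}
\overline X_s=\overline X_0-\int_0^s\xi_{T-u}\,du+\overline S_s,
\end{equation}
where $\overline S$ is a free Brownian motion for the reversed filtration and $\xi_t$ is the tuple of conjugate variables of $X_t$. He deduced that, for almost every $t$, these variables belong to the domain of the closure $\overline\partial$ of the free difference quotient, and that
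\begin{equation}\label{eq:Dab}
\Phi(s)-\Phi(t)\geq\int_s^tI(u)\,du,\qquad I(u)=\sum_j\|\overline\partial\xi_{j,u}\|^2,\qquad 0<s<t.
\end{equation}
This holds relative to any subalgebra $B$ and covariance $\eta$. The classical counterpart of \eqref{eq:Dab} is an identity. Equality was expected in the free case too, and it would follow if $\overline X$ were a strong solution of \eqref{eq:SDE} \cite[Section 3.3]{Dab14}.

Our main result is that all three properties fail, already for $B=\C$. For every $n\geq2$ there is an $n$-tuple with bounded conjugate variables for which $\Phi$ has a jump (Theorem \ref{thm:jump}). For this tuple \eqref{eq:Dab} is strict and $\overline X$ is not a strong solution (Corollary \ref{cor:strong}). A jump at time $t$ can never exceed $t^{-2}\sum_j\|X_j\|_2^2$, and we show that this bound is sharp when $n$ is unrestricted.

The inequality itself can be improved. With $\Delta_t=\partial^*\overline\partial$ computed at $X_t$, we prove for \emph{all} $t,\eps>0$ and all $(B,\eta)$ that
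\[
\Phi(t+\eps)\leq\sum_j\langle\xi_{j,t},(1+\eps\Delta_t)^{-1}\xi_{j,t}\rangle
\]
(Theorem \ref{thm:resolvent}). Letting $\eps\to0$ gives back \eqref{eq:Dab} and the almost everywhere regularity. For general $(B,\eta)$, ``almost every $t$'' cannot be replaced by ``every $t$'', and \eqref{eq:Dab} can be strict even when $\Phi$ is smooth (Theorem \ref{thm:amalg}). We do not know whether these last two phenomena occur for $B=\C$.

Several earlier works are close to ours. Under convexity hypotheses, strong solutions of the reversed equation are built in \cite{Dab16}. Brown \cite{Br} observed that small semicircular perturbations of generators of a property (T) factor remember some of its rigidity; see also \cite[Remark 2.3]{JS}. Recently OpenAI \cite{OAI} separated the microstates and non-microstates free entropies, and Jekel \cite{Je} separated free Fisher information from the limit of classical Fisher informations. Those two papers compare $\Phi^*$ with matrix models, whereas the continuity problem concerns $\Phi^*$ alone. We borrow from \cite{OAI} the cumulant estimate of Lemma \ref{lem:cumulant}. We also use Popa's deformation/rigidity method \cite{Po06}, in the form given to it for free products in \cite{IPP}. The main new step is a zero--one law: for suitable generators of a property (T) factor and small $t$, the algebra $W^*(X_t)$ contains either almost all of $X$ or almost none of it. Both cases occur, so the passage from one to the other is a jump.

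Section 1 collects the facts about conjugate variables that we need. It shows that continuity of $\Phi$ forces continuity of all conditional expectations onto $W^*(X_t)$, and gives the cumulant estimate. Section 2 proves the zero--one law. Section 3 contains the applications: the jumps in Section 3.1, the resolvent bound in Section 3.2, and the examples with amalgamation in Section 3.3.

\section{Preliminaries}

\subsection{Terminology}
All von Neumann algebras $(M,\tau)$ are tracial with separable predual, subalgebras are unital, and bimodules are normal. We write $E_N$ for the trace preserving conditional expectation onto $N$, and also for the corresponding projection of $L^2(M)$. A vector $\zeta$ in a $Q$-bimodule is \emph{central} if $x\zeta=\zeta x$ for all $x\in Q$. If $Q$ is diffuse, a multiple of the coarse bimodule $L^2(Q)\otimes L^2(Q)$ has no non-zero central vector. In a free product $M*L$, the $M$-bimodule $L^2(M*L)\ominus L^2(M)$ is a multiple of the coarse one.

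\subsection{Conjugate variables along a free Brownian motion}\label{sec:conj}
Let $B\subset M$ and let $\eta:B\to B$ be a normal, unital, $\tau$-symmetric completely positive map. Let $S_t=(S_{1,t},\dots,S_{n,t})$ be a $B$-free Brownian motion of covariance $\eta$, free from $X$ with amalgamation over $B$. Put
\[
X_t=X+S_t,\qquad N_t=W^*(B,X_t),\qquad E_t=E_{N_t}.
\]
The free difference quotient $\partial=(\partial_1,\dots,\partial_n)$ is the derivation on $B\langle X_t\rangle$ with $\partial B=0$ and $\partial_iX_{j,t}=\delta_{ij}1\otimes1$. It takes values in $\cH(N_t,\eta E_B)^n$, where $\cH(N_t,\eta E_B)$ is the separated completion of $N_t\otimes N_t$ for $\langle a\otimes b,a'\otimes b'\rangle=\tau(b^*\eta(E_B(a^*a'))b')$.

We use the following results of \cite{Vo98,Sh00}. For $t>0$ the adjoint $\partial^*$ is defined on all polynomial tensors, so $\partial$ is well defined and closable. The conjugate variables $\xi_{j,t}=\partial_j^*(1\otimes1)$ satisfy
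\begin{equation}\label{eq:xi}
\xi_{j,t}=t^{-1}E_tS_{j,t},\qquad E_u\xi_{j,t}=\xi_{j,u}\quad(u\geq t).
\end{equation}
The function $\Phi(t)=\sum_j\|\xi_{j,t}\|_2^2$ is non-increasing and right continuous. Since $S_t-E_tS_t=-(X-E_tX)$, we have
\begin{equation}\label{eq:mmse}
\Phi(t)=\frac nt-\frac1{t^2}\sum_j\|X_j-E_tX_j\|_2^2.
\end{equation}
For $f\in L^2(N_t)$, put $\cE_t(f)=\|\overline\partial f\|^2$ if $f\in D(\overline\partial)$, and $\cE_t(f)=\infty$ otherwise. This form is lower semicontinuous, with generator $\Delta_t=\partial^*\overline\partial$. We set $I(t)=\sum_j\cE_t(\xi_{j,t})$.

By freeness of the increments, $E_t$ agrees on $W^*(B,X,S_v:v\leq t)$ with the expectation onto the decreasing algebra $W^*(B,X_u:u\geq t)$. Hence $\xi_t$ is a reversed martingale, and $t\mapsto\|E_ta\|_2$ is non-increasing for $a\in W^*(B,X)$.

\subsection{Creation operators and continuity of conditional expectations}\label{sec:fock}
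From here to the end of Section 3.1 we take $B=\C$. Let $S=(S_1,\dots,S_n)$ be a standard semicircular family, free from a tracial algebra $P$, and let $M=W^*(P,S)$. Recall from \cite{Sh99} that
\[
L^2(M)=\bigoplus_{k\geq0}L^2(P)\otimes(\C^n\otimes L^2(P))^{\otimes k}.
\]
The operators $\ell_j:\zeta\mapsto1\otimes e_j\otimes\zeta$ are isometries with mutually orthogonal ranges, all orthogonal to $L^2(P)$. They commute with the right action of $P$, and left multiplication by $S_j$ is $\ell_j+\ell_j^*$. The Fock description gives $\ell_j^*(pS_i)=(\ell_j^*p)S_i+\delta_{ij}\tau(p)$. By induction on the degree,
\begin{equation}\label{eq:annih}
\ell_j^*p=(\tau\otimes\id)\partial_{S_j}p,\qquad p\in P\langle S\rangle.
\end{equation}

Now take $P=W^*(X)$. The numbers $\Phi(t)$ and $\|E_ta\|_2$, for $a\in P$, depend only on the joint law of $(X,S_t)$. We may therefore compute them with $X_t=X+\sqrt tS$, and we use this model in Lemmas \ref{lem:cont} and \ref{lem:cumulant} and in Theorem \ref{thm:jump}. By \eqref{eq:annih}, for every polynomial $f$,
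\begin{equation}\label{eq:annih2}
\ell_j^*f(X_t)=\sqrt t\,(\tau\otimes\id)(\partial_jf(X_t)).
\end{equation}
In particular $\ell_j^*$ preserves $L^2(N_t)$. The boundedness of $(\tau\otimes\id)\partial_j$ was exploited earlier in \cite{Dab10}.

\begin{lemma}\label{lem:cont}
For $a\in L^2(M)$, the function $t\mapsto\|E_ta\|_2$ is lower semicontinuous on $[0,\infty)$. If $\Phi$ is continuous at $t>0$, then $E_s\to E_t$ strongly on $L^2(M)$ as $s\to t$.
\end{lemma}

\begin{proof}
As $f(X_s)\to f(X_t)$ for every polynomial $f$, we have $E_sE_t\to E_t$ strongly. Therefore
\begin{equation}\label{eq:lsc}
\|E_sa-E_ta\|_2^2=\|E_sa\|_2^2-\|E_ta\|_2^2+o(1),
\end{equation}
which proves the first assertion.

Suppose $\Phi$ is continuous at $t$. Since $s\Phi(s)=\sum_j\|E_sS_j\|_2^2$, summing \eqref{eq:lsc} over $a=S_j$ gives $E_sS_j\to E_tS_j$ in $L^2$. These elements are uniformly bounded, so they converge strongly as left multiplication operators.

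Let $\mathcal V$ be the closed subspace of those $a\in L^2(M)$ for which $E_sa\to E_ta$. It contains $1$. It is stable under left multiplication by $X_{j,t}$, because $\|X_{j,s}-X_{j,t}\|\to0$. Since $\ell_j^*$ preserves $L^2(N_s)$,
\[
E_s\ell_j=E_s\ell_jE_s=E_s(S_j-\ell_j^*)E_s=\big(E_s(S_j)-\ell_j^*\big)E_s,
\]
so $\mathcal V$ is also stable under $\ell_j$.

Assume that $\mathcal V$ contains all polynomials in $(X,S)$ of degree at most $r$, and let $p$ be one of them. By \eqref{eq:annih}, $\ell_j^*p$ is another. Thus $S_jp=\ell_jp+\ell_j^*p$ and $X_jp=X_{j,t}p-\sqrt tS_jp$ lie in $\mathcal V$. By induction $\mathcal V=L^2(M)$.
\end{proof}

\subsection{A bound by free cumulants}
The next lemma is a variant of \cite[Proposition 3.2]{OAI}, which is also discussed in \cite{Je}. We include the proof.

\begin{lemma}\label{lem:cumulant}
Suppose that $\sum_{i_1,\dots,i_k}|\tau(X_{i_1}\cdots X_{i_k})|^2\leq\delta^k$ for all $k\geq1$. Then $\sum_j\|E_tX_j\|_2^2\leq512\,\delta$ for $t\geq512\,\delta$.
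\end{lemma}

\begin{proof}
Let $\kappa_k$ be the array of free cumulants of $X$ of order $k$. By M\"obius inversion \cite{NS}, it is a sum over at most $4^k$ non-crossing partitions, with coefficients bounded by $4^k$. Each term is a tensor product of arrays of moments, so it has $\ell^2$ norm at most $\delta^{k/2}$. Hence $\|\kappa_k\|_{\ell^2}^2\leq(256\,\delta)^k$.

Let $f$ be a monomial in $X_t$. In the moment--cumulant formula for $\tau(X_jf)$, group the partitions according to the block of the first letter. This block selects $k\geq0$ letters of $f$, with indices $i_1,\dots,i_k$. By freeness it contributes $\kappa_{k+1}(X_j,X_{i_1},\dots,X_{i_k})$, while the $k+1$ gaps contribute their traces. Iterating \eqref{eq:annih2}, we obtain
\[
\tau(X_jf)=\sum_{k\geq0}t^{-k/2}\sum_{i_1,\dots,i_k}\kappa_{k+1}(X_j,X_{i_1},\dots,X_{i_k})\,\tau(\ell_{i_k}^*\cdots\ell_{i_1}^*f).
\]
This extends to polynomials by linearity. The vectors $\ell_{i_1}\cdots\ell_{i_k}1$ are orthonormal, so the Cauchy--Schwarz and Bessel inequalities give
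\[
\sum_j\|E_tX_j\|_2^2\leq\sum_{k\geq0}t^{-k}(256\,\delta)^{k+1}\leq512\,\delta.\qedhere
\]
\end{proof}

\section{A zero--one law for conditional expectations}

\subsection{Setting}
Let $\Gamma=SL_3(\mathbb Z)$, which has property (T) and infinite conjugacy classes. Let $Q=L(\Gamma)$, a II$_1$ factor, and fix $\delta\in(0,1)$.

\medskip
\noindent\textbf{Assumption (R).} The self-adjoint elements $x_1,\dots,x_m$ generate $Q$ and satisfy $\sum_ix_i^2=1$. On every $Q$-bimodule, the operator $A\zeta=\sum_ix_i\zeta x_i$ satisfies $\|A-\Pi_Q\|\leq\delta$, where $\Pi_Q$ is the projection onto the central vectors.

\begin{lemma}\label{lem:R}
For every $\delta\in(0,1)$ there is a tuple satisfying \textup{(R)}. Any such tuple satisfies the hypothesis of Lemma \ref{lem:cumulant}.
\end{lemma}

\begin{proof}
By property (T) \cite{BHV}, the averaging operator of a lazy simple random walk on $\Gamma$ has norm at most some $c<1$ on the orthogonal complement of the invariant vectors, in every unitary representation. Let $\mu$ be its $r$-th convolution power, where $c^r\leq\delta$. Take for the $x_i$ the elements $\mu(g)^{1/2}\operatorname{Re}u_g$ and $\mu(g)^{1/2}\operatorname{Im}u_g$, for $g$ in the support of $\mu$. They generate $Q$, and $\sum_ix_i^2=1$. As $\mu$ is symmetric, $A\zeta=\sum_g\mu(g)u_g\zeta u_g^*$. This proves (R).

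On the coarse bimodule $\Pi_Q=0$, so
\[
\sum_{i_1,\dots,i_k}|\tau(x_{i_1}\cdots x_{i_k})|^2=\langle A^k(1\otimes1),1\otimes1\rangle\leq\delta^k.\qedhere
\]
\end{proof}

For the rest of this section we assume (R). We let $s_1,\dots,s_r$, with $r\geq m$, be a standard semicircular family free from $Q$, and we put $M_0=Q*W^*(s_1,\dots,s_r)$. This is a II$_1$ factor.

\subsection{The noise on finite bimodules}
The following estimate is where rigidity enters. Its proof uses the deformation of \cite{IPP} and Popa's angle doubling argument \cite{Po06}.

\begin{lemma}\label{lem:noise}
Let $\cK$ be a $Q$-$M_0$ bimodule of finite dimension as a right $M_0$-module. Then the operator $R\zeta=\sum_{i=1}^mx_i\zeta s_i$ has norm at most $2$ on $\cK$.
\end{lemma}

\begin{proof}
The operator $R$ preserves every sub-bimodule. By a maximality argument, it suffices to show that every non-zero $\cK$ has a non-zero sub-bimodule on which $\|R\|\leq2$. Write $\cK=pL^2(M_0)^{\oplus d}$, where $p\in M_d(M_0)$ is a projection and $Q$ acts by a normal unital homomorphism $\varrho:Q\to pM_d(M_0)p$.

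Let $\widetilde M=M_0*W^*(s_1',\dots,s_r')$, where $s'$ is a new standard semicircular family. Define automorphisms $\alpha_\theta$ and $\beta$ of $\widetilde M$, both trivial on $Q$, by
\[
\alpha_\theta(s_i)=\cos\theta\,s_i+\sin\theta\,s_i',\qquad\alpha_\theta(s_i')=-\sin\theta\,s_i+\cos\theta\,s_i',
\]
and $\beta(s_i)=s_i$, $\beta(s_i')=-s_i'$. Then $\beta\alpha_\theta=\alpha_{-\theta}\beta$. Extend these maps entrywise to matrices, and put $\varrho_\theta=\alpha_\theta\circ\varrho$. The $Q$-bimodule $p\big(L^2(M_d(\widetilde M))\ominus L^2(M_d(M_0))\big)p$ is contained in a multiple of the coarse one, so
\begin{equation}\label{eq:comm}
\varrho(Q)'\cap pM_d(\widetilde M)p\subset M_d(M_0).
\end{equation}

Call $\theta$ \emph{good} if there is a non-zero partial isometry $w\in\alpha_\theta(p)M_d(\widetilde M)p$ with $\varrho_\theta(x)w=w\varrho(x)$ for all $x\in Q$.

Small angles are good. Indeed, let $Q$ act on $\alpha_\theta(p)L^2(M_d(\widetilde M))p$ by $\varrho_\theta$ on the left and by $\varrho$ on the right, and let $\zeta=\alpha_\theta(p)p$. As $\theta\to0$, both $\zeta$ and $A\zeta=\sum_i\varrho_\theta(x_i)\varrho(x_i)$ tend to $p$ in $L^2$. So $\|A\zeta\|_2>\delta\|\zeta\|_2$ for small $\theta$, and (R) gives a non-zero central vector. We take $w$ from its polar decomposition.

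If $\theta$ is good, so is $2\theta$. Indeed, $w^*w$ lies in $M_d(M_0)$ by \eqref{eq:comm}, so it is fixed by $\beta$. Hence $w_1=w\beta(w)^*$ is a non-zero partial isometry, and $\varrho_\theta(x)w_1=w_1\varrho_{-\theta}(x)$. Then $\alpha_\theta(w_1)$ works for the angle $2\theta$.

Starting from $\theta=2^{-l}\pi/2$ with $l$ large, we conclude that $\pi/2$ is good. Fix a corresponding $w$ and write $\alpha=\alpha_{\pi/2}$. The projection $p'=\alpha^{-1}(ww^*)\leq p$ commutes with $\varrho(Q)$, so it lies in $M_d(M_0)$ by \eqref{eq:comm}. Thus $\cK'=p'L^2(M_0)^{\oplus d}$ is a non-zero sub-bimodule. For $\zeta\in\cK'$, put $\zeta'=w^*\alpha(\zeta)$. Then $\alpha(\zeta)=w\zeta'$, and
\[
\alpha(R\zeta)=\sum_i\varrho_{\pi/2}(x_i)\,w\zeta's_i'=w\sum_i\varrho(x_i)\zeta's_i'.
\]
By Section \ref{sec:fock}, with left and right exchanged, right multiplication by $s_i'$ on $L^2(\widetilde M)$ equals $r_i+r_i^*$. Here the $r_i$ are isometries with orthogonal ranges that commute with the left action of $M_0$. The operator $V=\sum_i\varrho(x_i)r_i$ satisfies $V^*V=\varrho(\sum_ix_i^2)\leq1$. Therefore $\|R\zeta\|=\|w(V+V^*)\zeta'\|\leq2\|\zeta\|$.
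\end{proof}

\subsection{The dichotomy}
Fix $k\geq1$, and let $M=M_k(\C)\otimes M_0$ and $P=M_k(\C)\otimes Q$. The matrix factor will serve to reduce the number of variables to two. For a von Neumann subalgebra $N\subset M$, define
\[
q(N)=\frac1k\sum_{a,b=1}^k\sum_{i=1}^m\|E_N(e_{ab}\otimes x_i)\|_2^2\in[0,1].
\]
Note that $q(P)=1$.

\begin{proposition}\label{prop:01}
Let $t,\gamma\geq0$ and $\eps$ satisfy $\delta+2\sqrt t+km\gamma\leq\eps\leq1/12$. Suppose that $N$ contains elements $y_{abi}$ with
\[
\|y_{abi}-e_{ba}\otimes(x_i+\sqrt t\,s_i)\|\leq\gamma\qquad(1\leq a,b\leq k,\ 1\leq i\leq m).
\]
Then either $q(N)\leq2\eps$ or $q(N)\geq1-2\eps$.
\end{proposition}

\begin{proof}
On any $P$-$M$ bimodule, let $\Pi$ be the projection onto the $P$-central vectors, and define
\[
T_0\zeta=\frac1k\sum_{a,b,i}(e_{ab}\otimes x_i)\,\zeta\,(e_{ba}\otimes x_i),\qquad
T\zeta=\frac1k\sum_{a,b,i}(e_{ab}\otimes x_i)\,\zeta\,y_{abi}.
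\]
The map $\Pi_k\zeta=\frac1k\sum e_{ab}\zeta e_{ba}$ is the projection onto the $M_k(\C)$-central vectors. We have $T_0=\Pi_kA$ and $\Pi=\Pi_k\Pi_Q$, so $\|T_0-\Pi\|\leq\delta$. Moreover $\|T-T_0-\sqrt t\,\Pi_kR\|\leq km\gamma$. By Lemma \ref{lem:noise},
\begin{equation}\label{eq:T}
\|T-\Pi\|\leq\eps\quad\text{on every bimodule of finite right $M$-dimension.}
\end{equation}
This applies to $L^2(M)$. There $\Pi$ is the projection onto $\C1$, because $Q$ is a factor and $L^2(M_0)\ominus L^2(Q)$ is a multiple of the coarse bimodule.

Let $e=e_N$ be the Jones projection, and let $\langle M,e\rangle$ be the basic construction with its trace $\Tr(xey)=\tau(xy)$. Consider the $P$-$M$ bimodule $\cH=L^2(\langle M,e\rangle,\Tr)$. The vector $c=\Pi e$ is the element of least norm in the closed convex hull of $\{ueu^*:u\in\mathcal U(P)\}$. Hence $c\in P'\cap\langle M,e\rangle$ and $0\leq c\leq1$. Since $\langle T_0e,e\rangle=q(N)$,
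\begin{equation}\label{eq:q}
\big|q(N)-\|c\|_{\cH}^2\big|\leq\delta.
\end{equation}
Let $f\in P'\cap\langle M,e\rangle$ be the support projection of $c$. Viewing it as an operator on $L^2(M)$, put
\[
\varphi=\langle f1,1\rangle=\Tr(efe)=\|fe\|_{\cH}^2.
\]

\emph{Step 1: $\varphi$ is close to $0$ or to $1$.} On $L^2(M)$, the projection $f$ commutes with the left action of $P$ and the right action of $N$. It therefore commutes with $T$. By \eqref{eq:T},
\[
\varphi-\varphi^2=\|\Pi f1-f1\|_2^2=\|[\Pi,f]1\|_2^2\leq4\eps^2.
\]
So $\min(\varphi,1-\varphi)\leq8\eps^2$.

\emph{Step 2: $\varphi$ is close to $\|c\|_{\cH}^2$.} For $\lambda>0$, the projection $f_\lambda=1_{(\lambda,1]}(c)$ commutes with $P$ and has finite trace. Under the isomorphism $\cH\cong L^2(M)\otimes_NL^2(M)$, the sub-bimodule $f_\lambda\cH$ becomes $(f_\lambda L^2(M))\otimes_NL^2(M)$. Its right $M$-dimension is $\Tr(f_\lambda)<\infty$. Applying \eqref{eq:T} and letting $\lambda\to0$, we get $\|T-\Pi\|\leq\eps$ on $f\cH$.

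The $y_{abi}$ commute with $e$, so $Te=ze$, where $z\in M$ is the image of $1\in L^2(M)$ under $T$. Thus $\|Te-e\|_{\cH}=\|z-1\|_2\leq\eps$. Left multiplication by $f$ is a bimodule map on $\cH$, so it commutes with $T$ and $\Pi$. In particular $\Pi(fe)=fc=c$, and
\[
\|fe-c\|_{\cH}\leq\|f(e-Te)\|_{\cH}+\|(T-\Pi)fe\|_{\cH}\leq2\eps.
\]
By Pythagoras' theorem, $0\leq\varphi-\|c\|_{\cH}^2\leq4\eps^2$.

Combining the two steps with \eqref{eq:q} gives $\min(q(N),1-q(N))\leq\delta+12\eps^2\leq2\eps$.
\end{proof}

\section{Applications to free Brownian motion}

\subsection{Jumps of free Fisher information}

\begin{theorem}\label{thm:jump}
Let $B=\C$.
\begin{enumerate}
\item For every $n\geq2$ and $t_0>0$, there is a bounded self-adjoint $n$-tuple $X$, with bounded conjugate variables, such that $\Phi(t_0-)>\Phi(t_0)$.
\item Every tuple satisfies $\Phi(t-)-\Phi(t)\leq t^{-2}\sum_j\|X_j\|_2^2$, and the constant $1$ is optimal. More precisely, for every $\eps>0$ there are a finite tuple with $\sum_j\|X_j\|_2^2=1$ and a time $t_c>0$ such that
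\[
\sum_j\|E_tX_j\|_2^2\geq1-2\eps\ \ \text{for }t<t_c,\qquad\sum_j\|E_tX_j\|_2^2\leq2\eps\ \ \text{for }t\geq t_c.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $0<\eps\leq1/12$. Choose $\delta>0$ so small that $t_1=512\,\delta$ satisfies $2\delta+2\sqrt{t_1}\leq\eps$. In particular $t_1\leq\eps$. Let $x_1,\dots,x_m$ satisfy (R).

(2) The upper bound follows from \eqref{eq:mmse}. For the example, take $X=(x_1,\dots,x_m)$, $k=1$ and $r=m$, so that $X_t=x+\sqrt t\,s$. Let $q(t)=q(N_t)=\sum_i\|E_tx_i\|_2^2$. This function is non-increasing and lower semicontinuous, hence right continuous, and $q(0)=1$. By Lemmas \ref{lem:cumulant} and \ref{lem:R}, $q(t_1)\leq512\,\delta\leq\eps$. By Proposition \ref{prop:01} with $\gamma=0$, the function $q$ takes no value in $(2\eps,1-2\eps)$ on $[0,t_1]$. So $t_c=\min\{t:q(t)\leq2\eps\}$ is positive and has the required property. By \eqref{eq:mmse}, the jump of $\Phi$ at $t_c$ is at least $(1-4\eps)t_c^{-2}$.

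(1) We start with $n=2$. Take $k=m$ and $r=2m^2$. Label the semicircular generators of $M_0$ as $s^j_{ab}$, with $j\in\{1,2\}$ and $1\leq a,b\leq m$, in such a way that $s^2_{ii}=s_i$. Let $S_j\in M_m(M_0)$ be the self-adjoint matrix with entries
\[
(S_j)_{aa}=m^{-1/2}s^j_{aa},\qquad(S_j)_{ab}=(2m)^{-1/2}\big(s^j_{ab}+\sqrt{-1}\,s^j_{ba}\big)\quad(a<b).
\]
The pair $(S_1,S_2)$ is semicircular over $P=M_m(Q)$, with covariance $E_P(S_iyS_j)=\delta_{ij}\tau(y)$ for $y\in P$. It is therefore a standard semicircular pair, free from $P$. For a large number $L$, define
\[
X_1=L^2\diag(1,2,\dots,m),\qquad
X_2=L\sum_{a<m}(e_{a,a+1}+e_{a+1,a})+m^{-1/2}\diag(x_1,\dots,x_m).
\]
These two elements generate $P$. Put $X_{j,t}=X_j+\sqrt tS_j$ and $q(t)=q(N_t)$. As before, $q$ is non-increasing and right continuous, with $q(0)=1$.

We first bound $q(t_1)$. We have $N_t\subset M_m(\C)\otimes N_t'$, where $N_t'$ is generated by the $x_i+\sqrt t\,s_i$ and the remaining $s^j_{ab}$. Lemma \ref{lem:cumulant}, applied to the $2m^2$-tuple $(x_1,\dots,x_m,0,\dots,0)$, gives
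\[
q(t_1)\leq\sum_i\|E_{N'_{t_1}}x_i\|_2^2\leq512\,\delta\leq\eps.
\]

Next we check the hypothesis of Proposition \ref{prop:01}. The following estimates are in operator norm and are uniform in $t\in[0,t_1]$, with $m$ fixed and $L\to\infty$. Choose real polynomials $g_a$ with $g_a(b)=\delta_{ab}$ for $1\leq b\leq m$. Then $p_a=g_a(L^{-2}X_{1,t})$ lies in $N_t$ and equals $e_{aa}+O(L^{-2})$. Since $\|X_{2,t}\|=O(L)$,
\begin{align*}
L^{-1}p_aX_{2,t}p_{a+1}&=e_{a,a+1}+O(L^{-1}),\\
\sqrt m\,p_iX_{2,t}p_i&=e_{ii}\otimes(x_i+\sqrt t\,s_i)+O(L^{-1}).
\end{align*}
Taking products and adjoints of these elements, we find $y_{abi}\in N_t$ as in Proposition \ref{prop:01}, with $\gamma=O(L^{-1})$. Fix $L$ so large that $m^2\gamma\leq\delta$.

Then $q$ takes no value in $(2\eps,1-2\eps)$ on $[0,t_1]$, so it is discontinuous at some $t_c\in(0,t_1]$. Now $q(t)$ is a finite linear combination of numbers $\|E_ty\|_2^2$ with $y\in W^*(X_1,X_2)$. By Lemma \ref{lem:cont}, $\Phi$ is discontinuous at $t_c$, which means that $\Phi(t_c-)>\Phi(t_c)$.

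For $n>2$, append $n-2$ zero variables. By additivity of $\Phi^*$ over free families \cite{Vo98}, this adds $(n-2)/t$ to $\Phi(t)$. Next replace $X$ by $X_{t_c/2}$, which has bounded conjugate variables by \eqref{eq:xi}. Finally, replacing $X$ by $\lambda X$ changes $\Phi(t)$ into $\lambda^{-2}\Phi(\lambda^{-2}t)$, so the jump can be moved to $t_0$.
\end{proof}

The tuple in (1) has finite Fisher information. It is therefore algebraically free \cite{MSW}, as assumed in \cite{Dab14}. Following that paper, we call the reversed process a \emph{strong solution} of \eqref{eq:SDE} if $\overline X_s\in W^*(\overline X_0,\overline S_u:u\leq s)$ for all $s$.

\begin{corollary}\label{cor:strong}
Let $X$ be as in Theorem \ref{thm:jump}\,(1), and let $J=\Phi(t_0-)-\Phi(t_0)$. For $0<s<t_0\leq t$,
\[
\Phi(s)-\Phi(t)\geq J+\int_s^tI(u)\,du.
\]
For $T>t_0$, the drift in \eqref{eq:SDE} is bounded in operator norm on $[0,T]$, but $\overline X$ is not a strong solution.
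\end{corollary}

\begin{proof}
For the inequality, apply \eqref{eq:Dab} on $[s,t_0-h]$ and on $[t_0,t]$, and let $h\to0$. The drift is bounded because $\xi_t=E_t\xi_0$.

If $\overline X$ were a strong solution, the reversed filtration would be $W^*(\overline X_0)*W^*(\overline S_u:u\leq s)$. This filtration is continuous \cite[Section 1.3]{Dab14}. The martingale $s\mapsto\xi_{T-s}$ would then be continuous in $L^2$, contradicting $J>0$.
\end{proof}

\subsection{Regularity of conjugate variables at a given time}
We return to a general pair $(B,\eta)$ and to the notation of Section \ref{sec:conj}.

\begin{theorem}\label{thm:resolvent}
For all $t,\eps>0$ and $f\in L^2(N_t)$,
\[
\|E_{t+\eps}f\|_2^2\leq\langle f,(1+\eps\Delta_t)^{-1}f\rangle.
\]
Consequently, for every $t>0$,
\begin{equation}\label{eq:dini}
\Phi(t+\eps)\leq\sum_j\langle\xi_{j,t},(1+\eps\Delta_t)^{-1}\xi_{j,t}\rangle,\qquad
I(t)\leq\liminf_{\eps\downarrow0}\frac{\Phi(t)-\Phi(t+\eps)}\eps.
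\end{equation}
\end{theorem}

Thus $\xi_t$ lies in the domain of $\overline\partial$ at every time where the lower limit in \eqref{eq:dini} is finite. Lebesgue's theorem on monotone functions then gives \eqref{eq:Dab}. For a scalar semicircular family, the first inequality in \eqref{eq:dini} is an equality.

\begin{proof}
Put $W=S_{t+\eps}-S_t$, which is free from $N_t$ over $B$. For $U\in\cH(N_t,\eta E_B)^n$, define $U\#W=\sum_jU_j\#W_j$, where $(a\otimes b)\#W_j=aW_jb$. This vector is orthogonal to $L^2(N_t)$ and has squared norm $\eps\|U\|^2$. Let $\cK$ be the closed space of all such vectors.

Let $g\in B\langle X_t+W\rangle$ and $h=E_tg$. We claim that $h\in B\langle X_t\rangle$ and that the projection of $g$ onto $\cK$ is $\partial h\#W$. This is a form of Voiculescu's coalgebra property \cite{Vo00}, and it follows from Wick's formula.

Indeed, let $g$ be a monomial. To compute $h$, choose $X_t$ or $W$ at each position, and pair the letters $W$ without crossings. Then replace each pair $W_i\,y\,W_j$ by $\delta_{ij}\eps\,\eta(E_By)\in B$, starting with the innermost pairs. Each term is a monomial in those letters $X_t$ that lie under no pair. The projection onto $\cK$ is given by the same rule, except that one letter $W_j$, lying under no pair, is left unpaired. Changing that letter into a marked letter $X_{j,t}$ is a bijection onto the terms of $\partial_jh$. This proves the claim.

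It follows that
\[
\eps\,\cE_t(E_tg)\leq\|g-E_tg\|_2^2.
\]
By lower semicontinuity, this extends to all $g\in L^2(N_{t+\eps})$. Take $g=E_{t+\eps}f$ and $h=E_tg$. Since $f-h$ is orthogonal to $g-h$,
\[
\|f-h\|_2^2+\eps\,\cE_t(h)\leq\|f-g\|_2^2=\|f\|_2^2-\|E_{t+\eps}f\|_2^2.
\]
By the spectral theorem, the minimum of the left side over all $h\in L^2(N_t)$ is $\|f\|_2^2-\langle f,(1+\eps\Delta_t)^{-1}f\rangle$. This proves the first assertion.

For \eqref{eq:dini}, take $f=\xi_{j,t}$ and use \eqref{eq:xi}. Then note that $\langle f,\Delta_t(1+\eps\Delta_t)^{-1}f\rangle$ increases to $\cE_t(f)$ as $\eps\downarrow0$.
\end{proof}

\subsection{Two examples with amalgamation}
We first show that, for $B=\C$, the gradient of a single conjugate variable admits no bound independent of the number of variables.

\begin{lemma}\label{lem:large}
For every $k\geq1$ there is a finite tuple $(X_0,\dots,X_r)$, with $\|X_0\|=2$, such that $\cE_1(\xi_{0,1})\geq k/17$ for $B=\C$.
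\end{lemma}

\begin{proof}
Let $C_j$ be the orthonormal Chebyshev polynomials of the semicircle law. Let $a$, $S_0$ and $s_l,S_l,S_l'$ $(1\leq l\leq D)$ form a standard semicircular family. Put $w_l=C_k(s_l)$ and $\theta=(2^k/D)^{1/2}$, and write $\{x,y\}=xy+yx$. Our tuple consists of $X_0=a$, the $s_l$ and the $\theta\{w_l,a\}$. At time $1$ it becomes
\[
Y_0=a+S_0,\qquad Y_l=s_l+S_l,\qquad Y_l'=\theta\{w_l,a\}+S_l'.
\]
Write $E=E_1$. We let $D\to\infty$, and implied constants depend only on $k$. For a member $z$ of a semicircular family, $\ell_z$ denotes its creation operator, so that $\ell_z^*=(\tau\otimes\id)\partial_z$.

\emph{Step 1.} Put $\sigma_l=(s_l+S_l)/\sqrt2$, $z_l=(s_l-S_l)/\sqrt2$ and $\hat w_l=2^{-k/2}C_k(\sigma_l)$. We claim that
\begin{equation}\label{eq:w}
\|E(w_l-\hat w_l)\|_2=O(\theta).
\end{equation}
In the Fock space, $w_l$ is the $k$-th tensor power of $(\sigma_l+z_l)/\sqrt2$. Expanding according to the first occurrence of $z_l$ gives
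\[
w_l-\hat w_l=\sum_{j<k}2^{-(j+1)/2}\,C_j(\sigma_l)\,\ell_{z_l}\big(C_{k-1-j}(s_l)\big).
\]
As $C_j(\sigma_l)$ is a polynomial in $Y$, it suffices to show that $\|\ell_{z_l}^*g\|_2=O(\theta)\|g\|_2$ for all polynomials $g$ in $Y$. Use $(\sigma_l,z_l)$ as generators in place of $(s_l,S_l)$. Among the $Y$'s, only $Y_l'$ depends on $z_l$. We have $\partial_{z_l}Y_l'=\theta\sum_\nu p_\nu\otimes q_\nu$, a fixed finite sum of polynomials in $a,\sigma_l,z_l$. The chain rule and traciality give
\[
\ell_{z_l}^*g=\theta\sum_\nu q_\nu\,\ell_{S_l'}^*(p_\nu g),
\]
and \eqref{eq:w} follows.

\emph{Step 2.} Put $F=\theta\sum_l\{Y_l',\hat w_l\}$, a polynomial in $Y$. We claim that
\begin{equation}\label{eq:Ea}
\|4Ea-Y_0-F\|_2=O(\theta).
\end{equation}
Let $f$ be a polynomial in $Y$, and write $\partial_{Y_l'}f=\sum f'\otimes f''$. The identity $\tau(af)=(\tau\otimes\tau)\partial_af$ and the chain rule give
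\[
\tau(af)=\tau(S_0f)+\theta\sum_l\Lambda_l(w_l),\qquad
\Lambda_l(b)=\sum\big(\tau(f'b)\tau(f'')+\tau(f')\tau(bf'')\big).
\]
Since $\hat w_l$ does not involve $S_l'$, we have $\Lambda_l(\hat w_l)=\tau(\{S_l',\hat w_l\}f)$. Since $f'$ and $f''$ lie in $N_1$, \eqref{eq:w} gives
\[
|\Lambda_l(w_l-\hat w_l)|\leq O(\theta)\big(\|\ell_{S_l'}^*f\|_2+\|\ell_{S_l'}^*(f^*)\|_2\big).
\]
The $\ell_{S_l'}$ have orthogonal ranges, so these errors contribute in total $O(\theta^2\sqrt D)\|f\|_2=O(\theta)\|f\|_2$. Hence, up to an error $O(\theta)$ in $L^2$,
\[
Ea=E\Big(S_0+\theta\sum_l\{S_l',\hat w_l\}\Big)=Y_0+F-E\Big(a+\theta^2\sum_l\{\{w_l,a\},\hat w_l\}\Big).
\]
The terms of the last sum are free over $W^*(a)$, and each has conditional expectation $2^{1-k}a$ onto $W^*(a)$. So $\theta^2$ times this sum equals $2a+O(\theta^2\sqrt D)$ in $L^2$. This proves \eqref{eq:Ea}.

\emph{Step 3.} Let $U_l=\partial_{Y_l}F=\theta\{Y_l',\partial_{Y_l}\hat w_l\}$ for $1\leq l\leq D$. Let $U$ be the vector with these components and all other components zero. From $\partial C_k=\sum_{i+j=k-1}C_i\otimes C_j$ we get $\|\partial_{Y_l}\hat w_l\|^2=2^{-k-1}k$. Since $Y_l'=S_l'+O(\theta)$ in norm and $S_l'$ is free from $\sigma_l$, it follows that $\|U\|^2\to k$.

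Return to the original generators, and set $G_l=\partial_{S_l}^*U_l$. This is given by Voiculescu's formula
\[
\partial_S^*(b\otimes b')=bSb'-\big((\id\otimes\tau)\partial_Sb\big)b'-b\,(\tau\otimes\id)\partial_Sb'.
\]
So $G_l$ is a polynomial in $a,s_l,S_l,S_l'$ of norm $O(\theta)$. The $G_l$ are mutually orthogonal, because $\partial_{S_l}G_{l'}=0$ for $l\neq l'$. Thus $G=\sum_lG_l$ satisfies $\|G\|_2=O(1)$.

For polynomials $f$ in $Y$ we have $\langle f,G\rangle=\langle\partial f,U\rangle$. By closure, $|\langle f,G\rangle|\leq\cE_1(f)^{1/2}\|U\|$ for all $f\in L^2(N_1)$. Finally $\xi_{0,1}=Y_0-Ea$, while $\langle Y_0,G\rangle=0$ and $\langle F,G\rangle=\|U\|^2$. By \eqref{eq:Ea}, $\langle\xi_{0,1},G\rangle\to-k/4$. Hence $\liminf_D\cE_1(\xi_{0,1})\geq k/16$.
\end{proof}

\begin{theorem}\label{thm:amalg}
\leavevmode
\begin{enumerate}
\item There are a pair $(B,\eta)$, with $B$ a direct sum of matrix algebras, and one bounded self-adjoint variable whose conjugate variable at time $1$ is not in $D(\overline\partial)$.
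\item There are a pair $(B,\eta)$, with $B$ abelian, and two bounded self-adjoint variables with the following properties. The function $\Phi$ is $C^\infty$ on $(0,\infty)$, the conjugate variables lie in $D(\overline\partial)$ at every positive time, and \eqref{eq:Dab} is strict on some interval.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Fix $k$ and take $(X_0,\dots,X_r)$ from Lemma \ref{lem:large}. Choose a matrix algebra $B_k$ containing self-adjoint unitaries $b_0,\dots,b_r$ that are orthonormal for the trace. Choose weights $\lambda_j>0$ with sum $1$ such that $\lambda_0\geq1/2$ and $\sum_{j\geq1}\sqrt{\lambda_j}\|X_j\|\leq1$. Put
\[
\eta_k(b)=\sum_j\lambda_jb_jbb_j,\qquad
\mathbf X=\sum_j\sqrt{\lambda_j}\,b_j\otimes X_j,\qquad
\mathbf S_t=\sum_j\sqrt{\lambda_j}\,b_j\otimes S_{j,t}.
\]
Then $\|\mathbf X\|\leq3$, and $\mathbf S$ is a $B_k$-free Brownian motion of covariance $\eta_k$, free from $\mathbf X$ over $B_k$.

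Every linear map on $B_k$ is a sum of two-sided multiplications, so $B_k\langle\mathbf X_1\rangle=B_k\otimes\C\langle X_{0,1},\dots,X_{r,1}\rangle$. By \eqref{eq:xi}, the conjugate variable of $\mathbf X_1$ is $\boldsymbol\xi=\sum_j\sqrt{\lambda_j}\,b_j\otimes\xi_{j,1}$. The rule $1\otimes1\mapsto(\sqrt{\lambda_j}\,b_j\otimes1\otimes1)_j$ defines an isometric bimodule map
\[
\cH(B_k\otimes N_1,\eta_kE_{B_k})\longrightarrow\big(L^2(B_k)\otimes L^2(N_1)\otimes L^2(N_1)\big)^{r+1}.
\]
It carries the difference quotient of $\mathbf X_1$ to $\id\otimes\partial$, since both derivations vanish on $B_k$ and they agree on $\mathbf X_1$. Therefore
\[
\cE_1(\boldsymbol\xi)=\sum_j\lambda_j\,\cE_1(\xi_{j,1})\geq k/34.
\]

Now take the direct sum of these examples over $k=4^i$, $i\geq1$, with trace weights $2^{-i}$. The resulting variable has norm at most $3$. The central projections of the summands lie in $B$ and are fixed by $\eta$, so the conjugate variable and the form $\cE_1$ decompose along them. Thus $I(1)\geq2^i/34$ for every $i$, that is, $I(1)=\infty$.

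(2) Let $X$ be a pair as in Corollary \ref{cor:strong}, with associated $\Phi$, $I$, $t_0$ and $J$. Let $\nu=\psi(\lambda)\,d\lambda$ be a probability measure, with $\psi$ smooth and supported in $[1,2]$. Take $B=L^\infty(\nu)$, $\eta=\id$, $\mathbf X(\lambda)=\lambda^{-1/2}X$ and $\mathbf S_t=1\otimes S_t$. Denote the associated functions by $\boldsymbol\Phi$ and $\mathbf I$. Conditional expectations are computed fibre by fibre, so by scaling
\[
\boldsymbol\Phi(t)=\int\lambda\,\Phi(\lambda t)\,d\nu(\lambda)=t^{-2}\int u\,\Phi(u)\,\psi(u/t)\,du.
\]
This function is smooth. By Theorem \ref{thm:resolvent}, $\mathbf I(t)<\infty$ for every $t>0$.

A sequence of polynomials converging to a conjugate variable in graph norm has a subsequence that converges in graph norm in almost every fibre. Hence $\mathbf I(t)=\int\lambda^2I(\lambda t)\,d\nu(\lambda)$. Applying Corollary \ref{cor:strong} to the intervals $[\lambda t_0/2,\lambda t_0]$, for $1<\lambda<2$, we obtain
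\[
\boldsymbol\Phi(t_0/2)-\boldsymbol\Phi(t_0)-\int_{t_0/2}^{t_0}\mathbf I(u)\,du\geq J\int\lambda\,d\nu(\lambda)>0.\qedhere
\]
\end{proof}

\begin{remark}
For $B=\C$, two questions are left open. One is whether $I(t)$ is finite for every $t>0$. The other is whether the defect in \eqref{eq:Dab} consists only of the jumps of $\Phi$. Theorem \ref{thm:amalg} shows that a positive answer to either one would have to use a property special to the scalar case.
\end{remark}

\end{document}
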